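\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{mydef}{Definition}[section]
\newtheorem{mylemma}[mydef]{Lemma}
\newtheorem{mytheorem}[mydef]{Theorem}
\newtheorem{mycorollary}[mydef]{Corollary}
\newtheorem{myprop}[mydef]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{myremark}[mydef]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\M}{\mathbb{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title[Universality of the Integrability Problem]{Universality of the Integrability Problem for Two-Step Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

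\begin{document}

\begin{abstract}
A two-step nilpotent Lie algebra has the Darboux property if every smooth distribution that is formally isomorphic, at each point, to the standard distribution of the Lie algebra is locally isomorphic to it. We prove that, in a fixed dimension, every $F_\sigma$ subset of the real line is the locus where this property holds along some line of Lie brackets. Among rational brackets, neither those that have the property nor those that lack it can be enumerated by an algorithm. In particular, the integrability problem for transitive Lie pseudogroups is undecidable.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The Integrability Problem}

On a finite-dimensional Lie algebra, the 1-form
\begin{equation}
\phi_x=\int_0^1 e^{-t\,\mathrm{ad}_x}\,dt
\label{eqn:mcform}
\end{equation}
solves the Maurer-Cartan structure equation $d\phi+\frac12[\phi,\phi]=0$. Yudilevich \cite{Yudilevich}, motivated by Cartan's theory of Lie pseudogroups \cite{Cartan}, exhibited the Jacobi identity as the exact obstruction to this. Uniqueness requires no further condition: by the Frobenius theorem, any smooth coframe that satisfies the equation is locally a pullback of $\phi$.

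For transitive Lie pseudogroups, the uniqueness question is known as the \textit{integrability problem}. One is given a homogeneous analytic geometric structure, the model, and asks whether a smooth structure that is formally isomorphic to the model at every point must be locally isomorphic to it. The theorems of Frobenius, Darboux and Newlander-Nirenberg are instances. The answer is positive for models of finite type \cite{Guillemin,Tanaka}, for elliptic models \cite{Malgrange}, and for models invariant under the translations of $\R^n$ \cite{GoldschmidtSpencer}. Guillemin and Sternberg \cite{GuilleminSternberg} used Lewy's unsolvable equation to find a model for which it is negative, and Conn \cite{Conn} found further ones. See \cite{Goldschmidt} for a survey.

The question that remains is: \textit{for which models is the answer positive?} One would hope for a condition on the structure constants, in the manner of the Jacobi identity, or at least for a complete list of obstructions that can be checked one at a time. We show that neither exists.

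\subsection*{Two-Step Distributions}

It suffices to consider the most direct generalization of Darboux's theorem on contact structures. By a \textbf{bracket} of size $(r,s)$ we mean a surjective linear map $c:\Lambda^2\R^r\to\R^s$. It makes $\R^r\oplus\R^s$ into a Lie algebra with $\R^s$ central; the Jacobi identity is automatic. The kernel of the $\R^s$-component of \eqref{eqn:mcform} is the \textbf{standard distribution}
\begin{equation*}
D_c:\qquad dz-\tfrac12\,c(y,dy)=0,\qquad (y,z)\in\R^r\times\R^s .
\end{equation*}
These are the flat models of step two in the geometry of filtered manifolds \cite{Tanaka,Morimoto}.

A smooth distribution is \textbf{formally flat} of type $c$ if every point is the center of a chart in which it agrees with $D_c$ to infinite order at the origin. It is \textbf{flat} near a point if it agrees with $D_c$ throughout some chart around that point. We say that $c$ has the \textbf{Darboux property} if every formally flat distribution of type $c$ is flat near every point. This is the integrability problem for the model $D_c$. Darboux's theorem says that the property holds whenever $s=1$.

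Recall that a set is $F_\sigma$ if it is a countable union of closed sets. The effective version of this notion is recalled in Definition \ref{def:effective}.

\begin{maintheorem}
There are integers $r,s$ with the following property. For every $F_\sigma$ subset $S\subset\R$ there is a line $c_0+ac_1$, $a\in\R$, of brackets of size $(r,s)$ such that
\begin{equation*}
c_0+ac_1\text{ has the Darboux property}\quad\Longleftrightarrow\quad a\in S .
\end{equation*}
For $a\notin S$, some formally flat distribution of type $c_0+ac_1$ is flat near no point. If $S$ is effectively $F_\sigma$, then $c_0$ and $c_1$ can be chosen rational.
\end{maintheorem}

Thus there are lines along which Darboux's theorem holds exactly at the rational numbers, exactly on the Cantor set, or exactly at the integers that encode halting Turing machines. The Darboux property is not semi-algebraic, it is not invariant under Galois conjugation, and neither it nor its negation is recursively enumerable (Corollaries \ref{cor:algebraic} and \ref{cor:undecidable}).

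\subsection*{The Method}

The proof has two steps:
\begin{itemize}
\item Step 1 (Theorem \ref{thm:reduction}): to a homogeneous left-invariant operator $P$ on a Heisenberg group, with no continuous symmetries other than dilations, we attach a bracket $c_P$. We find all formally flat distributions of type $c_P$, and conclude that $c_P$ has the Darboux property if and only if $P$ is locally solvable.
\item Step 2 (Theorem \ref{thm:operators}): we construct families of such operators that are locally solvable exactly on a prescribed set of parameters.
\end{itemize}
The two steps are combined in Section \ref{section:locus}.

Both steps build on earlier ideas. The link between the integrability problem and the local solvability of invariant linear operators is due to Guillemin and Sternberg, Goldschmidt and Spencer, and Conn \cite{GuilleminSternberg,GoldschmidtSpencer,Conn}. The point of Step 1 is that an exact equivalence can be arranged for a bare distribution of step two. M\"uller and Ricci \cite{MullerRicci} showed that local solvability on Heisenberg groups can depend on Diophantine approximation. Undecidability results for differential equations go back to Adler \cite{Adler}, and the device of writing a Diophantine equation in commuting operators with integer spectrum is familiar from the work of Denef and Lipshitz \cite{DenefLipshitz} on power series solutions. Step 2 couples this device to Jordan blocks of variable size, and it is the Jordan blocks that produce arbitrary $F_\sigma$ sets.

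\subsection*{Final Remark}

The integers $r$ and $s$ come from a universal Diophantine equation and are very large. We do not determine the least size at which undecidability begins. We also do not know whether the set of all brackets of a given size with the Darboux property is itself $F_\sigma$.

\section{The distribution of a left-invariant operator}
\label{section:distribution}

In this section we carry out Step 1. We begin with notation.

Let $\h=\h_1\oplus\R T$ be the Heisenberg algebra of dimension $2m+1$, with $m\geq2$. The space $\h_1$ has a basis $X_1,\dots,X_{2m}$, and the only nonzero brackets are $[X_j,X_{m+j}]=2T$. Note that each $X_i$ commutes with some $X_j$, $j\neq i$. Let $H$ be the Heisenberg group, with exponential coordinates $(x^1,\dots,x^{2m},t)$ and left-invariant Maurer-Cartan form $\omega=\omega_1+\vartheta T$, where $\omega_1=\sum dx^i\,X_i$. For a function $w$ on $H$ with values in a vector space $E$, we write $d_Hw$ for the $\Hom(\h_1,E)$-valued function $X\mapsto Xw$.

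The enveloping algebra $U$ of $\h$ is the algebra of real left-invariant differential operators on $H$. It has no zero divisors, it is generated by $\h_1$, and it is graded, $U=\bigoplus U_k$, with $\h_1$ in degree one and $T$ in degree two.

\begin{mydef}
An operator $P\in U_d$ is \textbf{solvable} if it is surjective on germs of smooth functions at one, hence every, point of $H$. It is \textbf{asymmetric} if every grading-preserving derivation of $\h$ that sends $P$ into $\R P$ is scalar on $\h_1$.
\end{mydef}

Fix a nonzero $P\in U_d$ with $d\geq3$, and set
\begin{equation*}
E=U_{d-1}^*,\qquad \cB=U_d^*,\qquad \cA=\cA_P=\{p\in\cB: p(P)=0\}.
\end{equation*}
Since $U_d=\h_1U_{d-1}$, the formula $p(X)(Q)=p(XQ)$ embeds $\cB$ in $\Hom(\h_1,E)$. We define
\begin{equation*}
c_P:\Lambda^2(\h_1\oplus\cA)\to\R T\oplus E,\qquad c_P(X+p,\,X'+p')=[X,X']+p(X')-p'(X).
\end{equation*}
This map is surjective. Indeed, if $Q\in U_{d-1}$ is annihilated by all the $p(X)$, then $\h_1Q\subset\R P$, which forces $Q=0$.

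Let $\M=H\times E\times\cA$, with points $(x,v,p)$. A smooth function $\beta$ from an open subset of $H$ to $\Hom(\h_1,E)$ defines a distribution on the part of $\M$ above that subset:
\begin{equation*}
D[\beta]:\qquad \vartheta=0,\qquad dv=(p+\beta(x))\circ\omega_1 .
\end{equation*}
The distribution $D[0]$ is spanned by the fields $X+p(X)\partial_v$ and by the constant fields along $\cA$. Together with $T$ and the constant fields along $E$, they form a frame whose structure constants are those of $c_P$. Hence $D[0]$ near any point is isomorphic to $D_{c_P}$ near the origin, and we use $D[0]$ as our model.

Choose $p_0\in\cB$ with $p_0(P)=1$.

\begin{mytheorem}
\label{thm:reduction}
Let $P\in U_d$ be asymmetric, $d\geq3$. Then $c_P$ has the Darboux property if and only if $P$ is solvable. More precisely:
\begin{enumerate}
\item[(i)] For every smooth function $f$, the distribution $D[fp_0]$ is formally flat of type $c_P$. It is flat near a point above $x\in H$ if and only if $Pu=f$ has a smooth solution near $x$.
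\item[(ii)] Every formally flat distribution of type $c_P$ is locally isomorphic to some $D[fp_0]$.
\end{enumerate}
\end{mytheorem}

The first assertion follows from (i) and (ii), which we prove in turn.

\subsection{Flatness and the Equation $Pu=f$}

Let $\cV_1\subset\cV$ be the vertical bundles of the projections $\M\to H\times E$ and $\M\to H$.

\begin{mylemma}
\label{lemma:vertical}
Every local or formal isomorphism from $D[\beta]$ to $D[\beta']$ preserves $\cV_1$ and $\cV$.
\end{mylemma}

\begin{proof}
Write $D=D[\beta]$. The bracket of vector fields associates with each $Y\in D$ a linear map $D\to T\M/D$. For $Y\in\cV_1$ this map vanishes on $\cV_1$, so its rank is at most $2m$. If $Y$ projects to a nonzero $X\in\h_1$, its image contains $\{p(X):p\in\cA\}$. The annihilator of this subspace of $E$ is $\{Q:XQ\in\R P\}$, which has dimension at most one. The rank is therefore at least $\dim E-1\geq\dim U_2-1>2m$.

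This characterizes $\cV_1$. For formal isomorphisms we use the same characterization over the fraction field of the ring of formal power series. Finally, $D+[\cV_1,D]=\ker\vartheta$, and $\cV$ is the kernel of $d\vartheta$ on $\ker\vartheta$.
\end{proof}

We will use the following substitution. If $w$ is an $E$-valued function on $H$, then $(x,v,p)\mapsto(x,\,v+w,\,p+\beta+d_Hw-\beta')$ shows that
\begin{equation}
D[\beta]\cong D[\beta']\qquad\text{whenever $\beta+d_Hw-\beta'$ takes values in $\cA$.}
\label{eqn:substitution}
\end{equation}
A scalar function $u$ defines the $E$-valued function $Ju:Q\mapsto Qu$. Its derivative $d_HJu$ takes values in $\cB$, and $(d_HJu)(P)=Pu$. Therefore
\begin{equation}
D[fp_0]\cong D[(f-Pu)p_0].
\label{eqn:shift}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:reduction}(i)]
The operator $P$ has a non-characteristic hypersurface through every point $x$, so the Cauchy-Kovalevskaya recursion solves $Pu=f$ in formal power series at $x$. By Borel's lemma there is a smooth $u$ such that $f-Pu$ vanishes to infinite order at $x$. By \eqref{eqn:shift}, $D[fp_0]$ is formally flat, and it is flat wherever $Pu=f$ has a smooth solution.

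Conversely, let $\Phi$ be a local isomorphism from $D[0]$ to $D[fp_0]$ that sends the origin to a point above $x$. The submanifold $\{v=0,\,p=0\}$ is complementary to $\cV$, and each of its tangent vectors that lies in $D[0]+\cV$ lies in $D[0]$. By Lemma \ref{lemma:vertical}, its image has the corresponding properties. The image is thus a graph $v=w(x)$, $p=q(x)$ with $d_Hw=q+fp_0$. In particular, $d_Hw$ takes values in $\cB$. By Lemma \ref{lemma:poincare}(a) we have $w=Ju$ near $x$, and then $Pu=(d_Hw)(P)=f$.
\end{proof}

\subsection{Formal Symmetries}

The forms $\omega$ and $dv$ trivialize the bundles $T\M/\cV$ and $\cV/\cV_1$, with fibers $\h$ and $E$. The next proposition says that the resulting flat connections are determined by $D[0]$ alone.

\begin{myprop}
\label{prop:symmetries}
If $P$ is asymmetric, every formal isomorphism of $D[0]$, between any two points, acts on $T\M/\cV$ and on $\cV/\cV_1$ by constant matrices.
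\end{myprop}

\begin{proof}
By Lemma \ref{lemma:vertical}, the isomorphism has the form $(k(x),\varphi(x,v),\psi(x,v,p))$, where $k$ preserves $\ker\vartheta$. The action of $dk$ on $\h_1$ is conformally symplectic. It therefore extends to a graded automorphism $\alpha$ of $\h$ with coefficients in formal power series. The equation $dv=p\circ\omega_1$ is preserved precisely when
\begin{equation*}
\psi\circ\alpha=d_H\varphi+\varphi_v\circ p .
\end{equation*}
Differentiating in $p$ gives the first of the following conditions, and the second then follows:
\begin{equation*}
\varphi_v\circ\cA\circ\alpha^{-1}\subset\cA,\qquad d_H\varphi\circ\alpha^{-1}\in\cA .
\end{equation*}
Here scalars are extended to the fraction field of the power series ring. By Lemma \ref{lemma:stabilizer}, $\alpha P$ is a multiple of $P$, and $\varphi_v$ is a multiple of the action of $\alpha$ on $E$.

For any partial derivative $\partial$, the derivation $\alpha^{-1}\partial\alpha$ sends $P$ to a multiple of $P$. By asymmetry it is scalar on $\h_1$. Hence $\alpha|_{\h_1}$ is a scalar series times its constant term $\alpha_0$. Since $\alpha_0P\in\R P$, the natural action of $\alpha_0$ on $H\times E\times\cA$ is a symmetry of $D[0]$, with constant matrices. After composing with its inverse, we have scalar series $\rho$ and $\lambda$ such that
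\begin{equation*}
X_jk^i=\rho\,\delta^i_j,\qquad \varphi_v=\lambda\,\mathrm{id},\qquad d_H\varphi\in\cA .
\end{equation*}

Let $X_i$ and $X_j$ commute, with $i\neq j$. Then $X_j\rho=X_jX_ik^i=X_iX_jk^i=0$. Thus $\rho$ is constant, and $dk$ acts by $\rho$ on $\h_1$ and, taking brackets, by $\rho^2$ on $T$.

Since $\dim E\geq2$, equality of mixed partial derivatives shows that $\lambda$ does not depend on $v$. Differentiating the condition $d_H\varphi\in\cA$ in a direction $e\in E$, we find that $X\mapsto(X\lambda)e$ belongs to $\cB$. Evaluating on $X_iX_jQ=X_jX_iQ$, where $0\neq Q\in U_{d-2}$, and letting $e$ vary, we obtain
\begin{equation*}
(X_i\lambda)\,X_jQ=(X_j\lambda)\,X_iQ .
\end{equation*}
The elements $X_jQ$ and $X_iQ$ are linearly independent, so $\lambda$ is constant as well.
\end{proof}

\subsection{Solving the Maurer-Cartan Structure Equation}

On a formally flat manifold, the first of the two connections yields a solution of the structure equation of $\h$. Integrating it produces the coordinates that we need.

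\begin{proof}[Proof of Theorem \ref{thm:reduction}(ii)]
Let $D$ be a formally flat distribution on $M$. By Proposition \ref{prop:symmetries} and Lemma \ref{lemma:transport}, $M$ carries smooth subbundles $\cV_1\subset\cV$ and connections on $TM/\cV$ and $\cV/\cV_1$. Every formal isomorphism with the model matches them to infinite order with those of the model. Consequently, differential identities that these objects satisfy on $\M$ also hold on $M$. In particular, $\cV$ is integrable, $D\cap\cV=\cV_1$, the connections are flat, and the following three objects are parallel:
\begin{itemize}
\item the subbundle $D/\cV_1$ of $TM/\cV$;
\item the covariant differential of the projection $TM\to TM/\cV$, which is a section of $\Hom(\Lambda^2(TM/\cV),TM/\cV)$;
\item the subbundle of $\Hom(D/\cV_1,\cV/\cV_1)$ given by brackets with $\cV_1$.
\end{itemize}

Work near a point of $M$. Trivialize the two bundles by parallel frames which at that point come from a formal isomorphism. The three objects then become the constants $\h_1$, minus the bracket of $\h$, and $\cA$. The projection $TM\to TM/\cV$ becomes a form $\omega'\in\Omega^1(M;\h)$ with
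\begin{equation*}
d\omega'+\tfrac12[\omega',\omega']=0 .
\end{equation*}
Hence $\omega'=x^*\omega$ for a submersion $x:M\to H$ with vertical bundle $\cV$. The projection $\cV\to E$ is closed along the fibers of $x$, as it is in the model. It is therefore the restriction of $dv$ for a smooth $v:M\to E$. Since $dv$ vanishes on $\cV_1$, there is a smooth $\ell:M\to\Hom(\h_1,E)$ such that $dv=\ell\circ x^*\omega_1$ on $D$.

Let $y$ be any point of the neighborhood, and let $\Phi$ be a formal isomorphism from $(M,y)$ to the model. In our frames, $\Phi$ acts on the two bundles by constant matrices $A$ and $B$ that preserve the three objects. So $(x,v,p)\mapsto(Ax,Bv,BpA^{-1})$ is a symmetry of $D[0]$. Composing $\Phi$ with the inverse of this symmetry and with a left translation of $H$, we arrange that
\begin{equation}
\Phi=(x,\;v+w(x),\;\ell+d_Hw)
\label{eqn:normalized}
\end{equation}
for a formal $E$-valued series $w$ at $x(y)$.

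The last component of \eqref{eqn:normalized} takes values in $\cA$. Thus the class of $\ell$ modulo $\cA$ has zero derivative along $\cV$ at $y$. As $y$ is arbitrary, we can locally write $\ell=p+\beta(x)$, with $\beta$ smooth and $p:M\to\cA$. Comparison with \eqref{eqn:normalized} shows that $(x,v,p)$ is a chart, and in this chart $D=D[\beta]$.

It also shows that the condition $\beta+d_Hw\in\cB$ has a formal solution $w$ at every point. By Lemma \ref{lemma:poincare}(b), it locally has a smooth solution $w$. Put $f=(\beta+d_Hw)(P)$. Then $D[\beta]\cong D[fp_0]$ by \eqref{eqn:substitution}.
\end{proof}

\section{Operators with a prescribed solvability locus}
\label{section:operators}

In this section we carry out Step 2, using the Fock representation of $H$ (see \cite{Folland}). Equip $\mathbb{C}[z_1,\dots,z_m]$ with the inner product for which the monomials are orthogonal and $\|z^n\|^2=n!$, and set
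\begin{equation*}
\pi(X_j)=\partial_j-z_j,\qquad \pi(X_{m+j})=i(\partial_j+z_j),\qquad \pi(T)=i .
\end{equation*}
The adjoint of $\pi(P)$ is $\pi(P^t)$, where $P^t$ is the formal transpose of $P$. We need the following elements of $U_2$:
\begin{align*}
\Delta_j&=-\tfrac12(X_j^2+X_{m+j}^2), & \pi(\Delta_j)&=2z_j\partial_j+1,\\
B&=-\tfrac12(X_1X_2+X_{m+1}X_{m+2}), & \pi(B)&=z_1\partial_2+z_2\partial_1,\\
B'&=\tfrac12(X_{m+1}X_2-X_1X_{m+2}), & \pi(B')&=i(z_1\partial_2-z_2\partial_1).
\end{align*}
The element $\Lambda=\sum\Delta_j$ acts by $2\nu+m$ on homogeneous polynomials of degree $\nu$.

The following criterion is of a standard type (compare \cite{Hormander,CorwinRothschild,MullerRicci}). We prove it in the appendix in the form that we need.

\begin{myprop}
\label{prop:criterion}
Let $P\in U_d$ with $d$ even.
\begin{enumerate}
\item[(a)] Suppose that there are $C$ and $e\in\N$ with $\|h\|\leq C\|\pi(\Lambda^eP^t)h\|$ for all polynomials $h$. Then $P$ is solvable.
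\item[(b)] Suppose that there are homogeneous polynomials $h_j$ of norm one and degree $\nu_j\to\infty$ with $\|\pi(P^t)h_j\|=O(\nu_j^{-N})$ for every $N$. Then there is an $f\in C^\infty(H)$ such that $Pu=f$ has no smooth solution on any nonempty open set.
\end{enumerate}
\end{myprop}

\begin{mydef}
\label{def:effective}
A set $S\subset\R^l$ is \textbf{effectively $F_\sigma$} if its complement is $\bigcap_{k\in\N}O_k$, where each $O_k$ is a union of rational open boxes, and a single algorithm lists the boxes of $O_k$ given $k$.
\end{mydef}

\begin{mytheorem}
\label{thm:operators}
Let $S\subset\R^2$ be effectively $F_\sigma$. There are $m\geq2$, $d\geq3$ and a family of asymmetric operators $P_{a,b}\in U_d$, polynomial in $(a,b)$ with rational coefficients and of degree one in $a$, such that:
\begin{enumerate}
\item[(i)] if $(a,b)\in S$, then $P_{a,b}$ is solvable;
\item[(ii)] if $(a,b)\notin S$, then for some $f\in C^\infty(H)$ the equation $P_{a,b}u=f$ has no smooth solution on any nonempty open set;
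\item[(iii)] some rational $p_0\in U_d^*$ satisfies $p_0(P_{a,b})=1$ for all $(a,b)$.
\end{enumerate}
\end{mytheorem}

\begin{myremark}
The idea is as follows. Take a Jordan block of size $k+1$ whose diagonal entry has size one and whose off-diagonal entries have size $\rho$. Its inverse has size $\rho^k$. Solvability tolerates the loss of any fixed power of $\rho$, but not of all powers. We arrange that such blocks of size $k+1$ occur exactly when $(a,b)\in O_k$.
\end{myremark}

\subsection{The Construction}

Write $\R^2\setminus S=\bigcap O_k$. By taking finite intersections, we may assume that $O_0\supset O_1\supset\cdots$. Let $W$ be the set of integer tuples $(k,x,y,q)$, with $k\geq0$ and $q\geq1$, such that
\begin{equation*}
\Big[\frac{x-2}{q},\frac{x+2}{q}\Big]\times\Big[\frac{y-2}{q},\frac{y+2}{q}\Big]\subset O_k .
\end{equation*}
Since the square is compact, $W$ is recursively enumerable. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Matiyasevich}, every recursively enumerable set is Diophantine. Thus there is a polynomial $G$ with integer coefficients such that $(k,x,y,q)\in W$ if and only if $G(k,x,y,q,\gamma)=0$ for some $\gamma\in\N^g$. Put $m=16+g$.

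For natural numbers $k,n_3,\dots,n_m$, we call the span of the monomials
\begin{equation*}
z_1^jz_2^{k-j}z_3^{n_3}\cdots z_m^{n_m},\qquad 0\leq j\leq k,
\end{equation*}
a \textbf{sector}. Its degree is $\nu=k+n_3+\dots+n_m$. The space of polynomials is the orthogonal sum of the sectors. Both $\pi(B)$ and $\pi(B')$ preserve each sector. They have norm $k$ on it, since a unitary change of $z_1,z_2$ turns either of them into $z_1\partial_1-z_2\partial_2$. On a sector, $\Delta_1+\Delta_2$ acts by $\kappa=2k+2$, and $\Delta_j$ acts by $\delta_j=2n_j+1$ for $j\geq3$. We name the remaining quantities as follows:
\begin{gather*}
\theta=\delta_3,\qquad \rho=\delta_4,\qquad \xi=\delta_5-\delta_6,\qquad \eta=\delta_7-\delta_8,\\
x=n_9-n_{10},\qquad y=n_{11}-n_{12},\qquad q=n_{13}+1,\qquad \gamma=(n_{17},\dots,n_m).
\end{gather*}
A sector is \textbf{admissible} if $\theta=1$ and
\begin{equation}
\begin{aligned}
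G(k,x,y,q,\gamma)&=0, &\qquad \rho-q\kappa&=n_{14},\\
\rho^4-(q\xi-\rho^2x)^2&=n_{15}, &\qquad \rho^4-(q\eta-\rho^2y)^2&=n_{16}.
\end{aligned}
\label{eqn:admissible}
\end{equation}

Move all terms of \eqref{eqn:admissible} to one side and take the sum of squares. Express it in $\kappa,\delta_4,\dots,\delta_m$, clear denominators, and multiply each monomial of odd degree by $\theta$. Call the result $F_1$, and let $F=F_1^2+(\theta^2-1)^2$. Then $F$ is an even polynomial in $\kappa,\delta_3,\dots,\delta_m$ with integer coefficients. It vanishes on admissible sectors and is at least $1$ on all others.

Define an operator $L=L_{a,b}$ on each sector by
\begin{equation}
\begin{aligned}
L&=\mu+\tfrac12\rho\,\big(\pi(B)-i\theta\,\pi(B')\big),\\
\mu&=(\rho^2a-\theta\xi)+i\theta\,\big(1+(\rho^2b-\theta\eta)^2+\kappa\rho F\big).
\end{aligned}
\label{eqn:L}
\end{equation}
In this expression, replace $\kappa$, $\delta_j$, $\pi(B)$, $\pi(B')$, $i$ by $\Delta_1+\Delta_2$, $\Delta_j$, $B$, $B'$, $T$. Every monomial then has an even number of factors from $U_2$, so its degree is divisible by four. Multiplying the monomials by suitable powers of $-T^2$, which acts as the identity, we obtain a real homogeneous element $Q_{a,b}\in U$ with
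\begin{equation*}
\pi(Q_{a,b})=L_{a,b}.
\end{equation*}
It is polynomial in $(a,b)$ with rational coefficients, and of degree one in $a$. Finally, set
\begin{equation*}
P_{a,b}=Q_{a,b}R,\qquad R=X_1^4+\dots+X_{2m}^4 .
\end{equation*}

\subsection{The Estimates}

Let $\sigma$ denote the least singular value of $L$ on a sector.

\begin{mylemma}
\label{lemma:estimates}
If $(a,b)\in S$, there are $\epsilon>0$ and $e\in\N$ such that $\sigma\geq\epsilon(1+\nu)^{-e}$ on every sector. If $(a,b)\notin S$, there is a sequence of sectors with $\nu\to\infty$ along which $\sigma=O(\nu^{-N})$ for every $N$.
\end{mylemma}

\begin{proof}
On every sector, $|\mu|\geq1$ and $\|L-\mu\|\leq\theta\rho k$. If the sector is not admissible, then $|\mu|\geq\theta(1+\kappa\rho)$, so $\sigma\geq1$. On an admissible sector we have $L=\mu+\rho\,z_1\partial_2$, and
\begin{equation}
L^{-1}=\sum_{j=0}^k\mu^{-j-1}(-\rho\,z_1\partial_2)^j .
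\label{eqn:inverse}
\end{equation}

Suppose that $(a,b)\in S$. Then there is a $k_0$ such that $(a,b)\notin O_k$ for all $k\geq k_0$. Consider an admissible sector with $k\geq k_0$. Since $(k,x,y,q)\in W$, one of $|a-x/q|$ and $|b-y/q|$ exceeds $2/q$. By \eqref{eqn:admissible}, both $|\xi/\rho^2-x/q|$ and $|\eta/\rho^2-y/q|$ are at most $1/q$, and $\rho\geq q\kappa$. Using $1+t^2\geq|t|$, we get
\begin{equation*}
|\mu|\geq\max\big(|\rho^2a-\xi|,\,|\rho^2b-\eta|\big)\geq\rho^2/q\geq\rho\kappa .
\end{equation*}
So $\sigma\geq\rho(\kappa-k)\geq1$. On an admissible sector with $k<k_0$, formula \eqref{eqn:inverse} gives $\|L^{-1}\|\leq C\rho^{k_0}$, with $C$ depending only on $k_0$. As $\rho\leq2\nu+1$, the first assertion follows.

Suppose that $(a,b)\notin S$, and fix $k$. Then $(a,b)\in O_k$. For $q$ large, the integers $x,y$ nearest to $qa,qb$ satisfy $(k,x,y,q)\in W$. Fix such $x,y,q$, together with a $\gamma$ for which $G=0$. For each large odd $\rho$, choose even integers $\xi,\eta$ with $|\rho^2a-\xi|\leq1$ and $|\rho^2b-\eta|\leq1$. Then $|q\xi-\rho^2x|\leq q+\rho^2/2\leq\rho^2$, and likewise for $\eta$. These data therefore occur in an admissible sector, which can be chosen with $(\rho-1)/2\leq\nu\leq C_k\rho^4$.

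In this sector $|\mu|\leq3$. Apply \eqref{eqn:inverse} to the monomial containing $z_2^k$ and take the coefficient of the monomial containing $z_1^k$. This gives $\|L^{-1}\|\geq3^{-k-1}\rho^k$. Thus, for each $k$, there are sectors of arbitrarily large degree with $\sigma\leq C_k'\nu^{-k/4}$. A diagonal sequence proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operators}]
On each sector, $L$ and its adjoint have the same singular values. Lemma \ref{lemma:estimates} and Proposition \ref{prop:criterion} therefore give (i) and (ii) for $Q_{a,b}$. The operator $R=R^t$ is solvable by Proposition \ref{prop:criterion}(a), because
\begin{equation*}
\langle\pi(R)h,h\rangle=\sum_i\|\pi(X_i^2)h\|^2\geq\frac2m\,\|\pi(\Lambda)h\|^2\geq\|h\|^2 .
\end{equation*}
Hence (i) and (ii) hold for $P_{a,b}=Q_{a,b}R$.

For (iii), let $U'\subset U$ be the subalgebra generated by $T$ and the $\Delta_j$. Its elements act diagonally on monomials. By \eqref{eqn:L}, the class of $Q_{a,b}$ modulo $U'$ is nonzero and independent of $(a,b)$. The same is then true of the class of $P_{a,b}$ modulo $U'R$, and this gives $p_0$.

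It remains to check asymmetry. Write $Q_{a,b}=T^jQ'$ with $Q'\notin TU$. A derivation that preserves the grading and the line $\R P_{a,b}$ generates a one-parameter group of automorphisms. Up to scalars, this group preserves the nonzero image of $Q'R$ in the polynomial ring $U/TU=\R[X_1,\dots,X_{2m}]$. Being connected, it preserves each irreducible factor up to scalars, and hence also $\sum X_i^4$. It then preserves up to scalars the Hessian determinant of this quartic, which is a multiple of $\prod X_i^2$. So the group is diagonal. Since it preserves the line through $\sum X_i^4$, it is scalar on $\h_1$.
\end{proof}

\section{The Darboux locus}
\label{section:locus}

We now combine the two steps.

\begin{mytheorem}
\label{thm:family}
Let $S\subset\R^2$ be effectively $F_\sigma$. There is a family of brackets $c(a,b)$, polynomial in $(a,b)$ with rational coefficients and of degree one in $a$, such that $c(a,b)$ has the Darboux property if and only if $(a,b)\in S$. For $(a,b)\notin S$, some formally flat distribution of type $c(a,b)$ is flat near no point.
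\end{mytheorem}

\begin{proof}
Take $P_{a,b}$ and $p_0$ from Theorem \ref{thm:operators}. The map $\ell\mapsto\ell-\ell(P_{a,b})\,p_0$ identifies the fixed space $\cB/\R p_0$ with $\cA_{P_{a,b}}$. Under this identification, the brackets $c_{P_{a,b}}$ depend on $(a,b)$ in the required way. Now apply Theorem \ref{thm:reduction}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We apply Theorem \ref{thm:family} to the usual universal set, which we recall. List all pairs $(k_n,I_n)$, $n\geq1$, of a natural number and a rational open interval. A set $A$ of positive integers defines
\begin{equation*}
Z_A=\bigcap_k\ \bigcup_{n\in A,\ k_n=k}I_n .
\end{equation*}
The complements of the $Z_A$ are all the $F_\sigma$ subsets of $\R$, and the effective ones arise from recursively enumerable $A$.

Let $A_0,A_1,\dots$ be the standard enumeration of the recursively enumerable sets. Choose, computably in $n$, a finite union $V_n\subset(-1,2)$ of rational open intervals that meets the Cantor set exactly in the points whose $n$-th ternary digit is $2$. Put
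\begin{equation*}
O_k=\bigcup_{n:\,k_n=k}I_n\times\Big(V_n\cup\bigcup_{e:\,n\in A_e}\big(e+\tfrac52,\,e+\tfrac72\big)\Big).
\end{equation*}
The complement of $\bigcap O_k$ is effectively $F_\sigma$. Every $Z_A$ is the slice of $\bigcap O_k$ at a point $b$ of the Cantor set, and $Z_{A_e}$ is its slice at the integer $b=e+3$. The lines $a\mapsto c(a,b)$ of Theorem \ref{thm:family} therefore have all the stated properties.
\end{proof}

In the two corollaries, $(r,s)$ is as in the Main Theorem.

\begin{mycorollary}
\label{cor:algebraic}
The brackets of size $(r,s)$ with the Darboux property do not form a countable intersection of open sets. In particular, they do not form a semi-algebraic set. There are two Galois conjugate brackets over $\mathbb{Q}(\sqrt2)$ of which exactly one has the Darboux property.
\end{mycorollary}

\begin{proof}
Take $S=\mathbb{Q}$ and $S=\{\sqrt2\}$. The latter set is effectively $F_\sigma$.
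\end{proof}

\begin{mycorollary}
\label{cor:undecidable}
Every $\Sigma^0_2$ subset of $\N$ is many-one reducible to the set of rational brackets of size $(r,s)$ with the Darboux property. In particular, neither this set nor its complement is recursively enumerable.
\end{mycorollary}

\begin{proof}
A $\Sigma^0_2$ set is a union $S=\bigcup S_k$ in which the sets $\N\setminus S_k$ are recursively enumerable, uniformly in $k$. Taking $O_k=\R\setminus S_k$ shows that $S$ is effectively $F_\sigma$. The reduction is $a\mapsto c_0+ac_1$. Both the halting set and its complement are $\Sigma^0_2$.
\end{proof}

\begin{myremark}
A distribution is a $G$-structure, where $G$ is the stabilizer of a subspace. The local symmetries of $D_c$ form a transitive Lie pseudogroup defined by first-order equations with polynomial coefficients. So Corollary \ref{cor:undecidable} shows that no algorithm decides the integrability problem, either for $G$-structures with a homogeneous model or for transitive Lie pseudogroups. It also shows that any recursively enumerable list of checkable obstructions, or of checkable sufficient conditions, is incomplete.
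\end{myremark}

\appendix

\section{Facts on the Heisenberg Group and on Formal Isomorphisms}

This appendix contains the auxiliary results used in Sections \ref{section:distribution} and \ref{section:operators}.

\subsection{Truncated Modules}

In the first two lemmas the ground field may be any extension $K$ of $\R$. For $P\in U_d$, possibly zero, let $N_P=U/UP$, and let $N_P'$ be its part of degree at least $d-1$. The quotient $N_P/N_P'$ has a finite filtration by trivial modules of degree at most $d-2$.

\begin{mylemma}
\label{lemma:presentation}
The module $N_P'$ is generated by $U_{d-1}$, and its relations are generated by the kernel of $\h_1\otimes U_{d-1}\to U_d/KP$.
\end{mylemma}

\begin{proof}
The first claim holds because $\h_1$ generates $U$. For the second, we must show that $\Tor_1^U(K,N_P')$ lies in degrees at most $d$. Use the exact sequence
\begin{equation*}
\Tor_2^U(K,N_P/N_P')\to\Tor_1^U(K,N_P')\to\Tor_1^U(K,N_P).
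\end{equation*}
The last term lies in degree $d$. Since $m\geq2$, each $X_i\wedge T$ is the boundary of a multiple of some $X_i\wedge X_j\wedge X_{m+j}$. Hence $\Tor_2^U(K,K)=H_2(\h)$ lies in degree $2$, and the first term lies in degrees at most $d$.
\end{proof}

\begin{mylemma}
\label{lemma:stabilizer}
Let $P\neq0$, let $\alpha$ be a graded automorphism of $\h$, and let $g\in GL(E)$ satisfy $g\circ\cA_P\circ\alpha^{-1}\subset\cA_P$. Then $\alpha P\in KP$, and $g$ is a scalar multiple of $\alpha_*:e\mapsto e\circ\alpha^{-1}$.
\end{mylemma}

\begin{proof}
We have $\alpha_*\circ\cA_P\circ\alpha^{-1}=\cA_{\alpha P}$. So $g_1=g\alpha_*^{-1}$ satisfies $g_1\circ\cA_{\alpha P}\subset\cA_P$. The kernel in Lemma \ref{lemma:presentation} is the annihilator of $\cA_P$. Hence the transpose of $g_1$ extends to a homomorphism $N_P'\to N_{\alpha P}$ of degree zero.

By Poincar\'e duality for Lie algebras, $\Ext_U^j(K,U)=0$ for $j<\dim\h$. The resolution $0\to U\to U\to N_{\alpha P}\to0$ then gives $\Ext^1_U(K,N_{\alpha P})=0$, and hence $\Ext^1_U(N_P/N_P',N_{\alpha P})=0$. Our homomorphism therefore extends to a homomorphism $N_P\to N_{\alpha P}$ of degree zero. It sends $1$ to a scalar $\lambda$. Thus $g_1=\lambda\,\mathrm{id}$, so $\lambda\neq0$, and $\lambda P\in K\alpha P$.
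\end{proof}

\begin{mylemma}
\label{lemma:poincare}
Let $w$ and $\beta$ denote functions on open subsets of $H$ with values in $E$ and $\Hom(\h_1,E)$.
\begin{enumerate}
\item[(a)] If $w$ is smooth and $d_Hw$ takes values in $\cB$, then locally $w=Ju$ for a smooth $u$.
\item[(b)] If $\beta$ is smooth and the condition $\beta+d_Hw\in\cB$ has a formal solution $w$ at every point, then it has a smooth solution near every point.
\end{enumerate}
\end{mylemma}

\begin{proof}
Let $\cC$ be the $U$-module of smooth germs at a point. The complex computing $\Ext^*_U(\R,\cC)=H^*(\h;\cC)$ is the de Rham complex of germs, so these groups vanish in positive degrees. Let $I=\bigoplus_{k\geq d-1}U_k$. Since $U/I$ has a finite filtration by trivial modules,
\begin{equation*}
\Ext^1_U(U/I,\cC)=0,\qquad \Ext^1_U(I,\cC)=\Ext^2_U(U/I,\cC)=0 .
\end{equation*}
Let $\cB^\perp\subset\h_1\otimes U_{d-1}$ be the annihilator of $\cB$. Lemma \ref{lemma:presentation} with $P=0$ gives an exact sequence
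\begin{equation*}
U\otimes\cB^\perp\xrightarrow{\ \iota\ }U\otimes U_{d-1}\to I\to0 .
\end{equation*}
A germ $w$ is the same as a homomorphism $\tilde w:U\otimes U_{d-1}\to\cC$, and $\beta$ defines a homomorphism $\tilde\beta:U\otimes\cB^\perp\to\cC$. The condition $\beta+d_Hw\in\cB$ reads $\tilde\beta+\tilde w\circ\iota=0$.

In (a), $\tilde w$ descends to $I$ and hence extends to $U$. Take $u$ to be the image of $1$. In (b), $\tilde\beta$ sends each element of $\ker\iota$ to a function that vanishes at every point. So $\tilde\beta$ descends to the image of $\iota$. It then extends to $U\otimes U_{d-1}$, because $\Ext^1_U(I,\cC)=0$. Take $-\tilde w$ to be this extension.
\end{proof}

\subsection{Transport by Formal Isomorphisms}

The definition of formal flatness does not ask that the charts depend smoothly on the point. The following lemma supplies the smoothness that we need. By a \textbf{structure} on a manifold $M$ we mean here a pair of subbundles $\cV_1\subset\cV\subset TM$ together with connections on $TM/\cV$ and $\cV/\cV_1$.

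\begin{mylemma}
\label{lemma:transport}
Let $\tau$ be a structure on $\M$ preserved by all formal isomorphisms of $D[0]$. Every formally flat $(M,D)$ carries a smooth structure $\tau_D$ such that each formal isomorphism from $D$ to $D[0]$ sends the Taylor series of $\tau_D$ to that of $\tau$.
\end{mylemma}

\begin{proof}
Identify $\M$ with $\R^n$. Let $\mathcal G_l$ be the real algebraic group of $l$-jets of diffeomorphisms that fix $0$. The group $\mathcal G_{l+1}$ acts algebraically on $l$-jets of distributions at $0$. Let $\mathcal S_l$ be the stabilizer of the jet of $D[0]$, and let $\mathcal O_l$ be its orbit. The orbit is semi-algebraic and homogeneous, so it is an embedded submanifold.

For fixed $j$, the images of the $\mathcal S_l$ in $\mathcal G_j$ form a decreasing sequence of semi-algebraic subgroups. These are closed and have finitely many components, so the sequence stabilizes. The stable image in $\mathcal G_{j+1}$ maps onto the stable image in $\mathcal G_j$. Hence every element of a stable image is the jet of a formal automorphism of $D[0]$.

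By the value of a structure at a point we mean the 1-jets of the two subbundles together with the two connections at that point. Such values form a manifold on which $\mathcal G_2$ acts smoothly. Choose $l$ so that the image of $\mathcal S_l$ in $\mathcal G_2$ is stable. Then $\mathcal S_l$ fixes $\tau(0)$, and
\begin{equation*}
\Theta\big(g\cdot j^l_0D[0]\big)=g\cdot\tau(0)
\end{equation*}
defines a smooth equivariant map on $\mathcal O_l$.

In any chart of $M$, the jets $j^l_yD$, translated to the origin, lie in $\mathcal O_l$. Set $\tau_D(y)=\Theta(j^l_yD)$. This is smooth in $y$, it does not depend on the chart, and it returns $\tau$ for $D[0]$. Suppose that $D$ and $D[0]$ agree to infinite order at the center of a chart. Then so do the two maps $y\mapsto j^l_yD$ and $y\mapsto j^l_yD[0]$ into $\mathcal O_l$, and therefore so do $\tau_D$ and $\tau$. In particular, the 1-jets in $\tau_D$ are those of the underlying subbundles, so $\tau_D$ is a structure. By Borel's lemma, every formal isomorphism is the Taylor series of such a chart.
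\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}

(a) Let $2j=2e+d$. The hypothesis reads $\|\pi(T^j)h\|\leq C\|\pi(\Lambda^eP^t)h\|$, and it extends to smooth vectors by density. Both operators are real and homogeneous of the same degree. So the inequality persists, with the same constant, in the dilates of $\pi$ and in their complex conjugates. By the Plancherel theorem for $H$ (see \cite{Folland}),
\begin{equation*}
\|T^j\varphi\|_{L^2}\leq C\|\Lambda^eP^t\varphi\|_{L^2},\qquad \varphi\in C_c^\infty(H).
\end{equation*}
Since $T=\partial_t$, we have $\|\varphi\|_{L^2}\leq C'\|T^j\varphi\|_{L^2}$ for $\varphi$ supported in a fixed bounded neighborhood of $0$.

Apply these inequalities to the right-invariant derivatives of $\varphi$, which commute with $U$. Sobolev's inequality then gives $|\varphi(0)|\leq C''\|P^t\varphi\|_{C^N}$ for some $N$. By the Hahn-Banach theorem there is a generalized function $\Gamma$ with $P\Gamma=\delta_0$ near $0$. If $f$ is smooth with small support, then $u=f*\Gamma$ is smooth and $Pu=f$ near $0$.

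(b) Suppose that every $f$ has a solution on some nonempty open set. By Baire's theorem, there is an open set $\Omega$ such that the $f$ with a solution on $\Omega$ form a nonmeager subset of $C^\infty(H)$. After a translation, $0\in\Omega$. Fix a compact neighborhood $\Omega'\subset\Omega$ of $0$. Apply the open mapping theorem to the projection $(f,u)\mapsto f$ from the Fr\'echet space of pairs with $Pu=f|_\Omega$. It shows that every $f$ has a solution whose supremum on $\Omega'$ is controlled by a fixed continuous seminorm of $f$. Passing to complex-valued functions and taking $f=\bar\varphi$, we obtain
\begin{equation}
\|\varphi\|_{L^2}^2=\int u\,P^t\varphi\leq C\,\|\varphi\|_{C^N}\|P^t\varphi\|_{L^2}
\label{eqn:apriori}
\end{equation}
for all smooth $\varphi$ supported in $\Omega'$. We will contradict this inequality.

Write $\zeta_j=x^j+ix^{m+j}$. The matrix coefficient $\langle\pi(\cdot)h,1\rangle$ of a polynomial $h$ is $e^{it-|\zeta|^2/2}h(\zeta)$. For $\chi\in C_c^\infty(1,2)$, put
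\begin{equation*}
\psi_{h,\chi}(\zeta,t)=\int\chi(\lambda)\,e^{i\lambda t-\lambda|\zeta|^2/2}\,h(\sqrt\lambda\,\zeta)\,d\lambda .
\end{equation*}
For $Q\in U_k$ we have $Q\psi_{h,\chi}=\psi_{\pi(Q)h,\,\lambda^{k/2}\chi}$. Plancherel's theorem in $t$ gives $\|\psi_{h,\chi}\|_{L^2}=C_\chi\|h\|$, with $C_\chi>0$ if $\chi\neq0$. If $h$ has degree at most $\nu$, then $\|\pi(Q)h\|\leq C_Q(1+\nu)^{k/2}\|h\|$, and
\begin{equation}
\big\|(|\zeta|^2+|t|)^l\,\psi_{h,\chi}\big\|_{L^2}\leq C_{l,\chi}(1+\nu)^l\|h\| .
\label{eqn:moments}
\end{equation}
To verify \eqref{eqn:moments}, note that homogeneous components are orthogonal for radial weights, so we may take $h$ homogeneous of degree $\nu$. Each factor $t$ becomes a derivative in $\lambda$, which acts on $e^{-\lambda|\zeta|^2/2}h(\sqrt\lambda\,\zeta)$ as multiplication by $\nu/(2\lambda)-|\zeta|^2/2$. Each factor $|\zeta|^2$ costs $O(1+\nu)$, by the formula for Gaussian moments.

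Fix $\chi\neq0$. Let $\varphi_j$ be the product of $\psi_{h_j,\chi}(\nu_j\zeta,\nu_j^2t)$ with a fixed cutoff function that is supported in $\Omega'$ and equals $1$ near $0$. Where the cutoff differs from $1$, the dilated point satisfies $|\zeta|^2+|t|\geq\epsilon\nu_j^2$. By \eqref{eqn:moments}, the cutoff therefore changes the function, and each of its left-invariant derivatives, by an amount that decays in $L^2$ faster than every power of $\nu_j$.

It follows that $\|\varphi_j\|_{L^2}\geq\epsilon'\nu_j^{-m-1}$ for large $j$, and that $\|P^t\varphi_j\|_{L^2}$ decays faster than every power of $\nu_j$. By Sobolev's inequality, $\|\varphi_j\|_{C^N}$ grows at most polynomially in $\nu_j$. This contradicts \eqref{eqn:apriori}. \qed

\end{document}
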